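# Stationary geodesic nets equidistribute in every manifold of finite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian manifold of dimension at least two, and every complete one of finite volume, contains an equidistributed sequence of stationary geodesic nets. The nets are connected and embedded, have multiplicity one, and contain no closed geodesic. No genericity is assumed. This solves a problem of Nabutovsky and Parsch, proves a conjecture of Liokumovich and Staffa, and answers the analogue for nets of Bangert's question on manifolds of finite volume. On a closed manifold, every stationary 1-varifold of mass one is a limit of such nets, normalized by their length.

## 1. Introduction

Throughout, $M$ is a smooth, complete, connected Riemannian manifold without boundary, of dimension $d\ge2$. A *stationary geodesic net* is a finite graph embedded in $M$, with geodesic edges carrying positive integer multiplicities, such that at each vertex the outgoing unit tangents, counted with multiplicity, sum to zero. We address three problems.

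**A.** Does every closed $M$ contain a stationary geodesic net that contains no closed geodesic? This is Problem 2.0.1 of Nabutovsky and Parsch [NP].

**B.** Does every closed $M$ contain infinitely many distinct stationary geodesic nets? Liokumovich and Staffa [LS] conjectured this, as the one-dimensional analogue of Yau's conjecture on minimal surfaces.

**C.** Does every $M$ of finite volume contain a stationary geodesic net? This is the version for nets, discussed in [Be], of Bangert's question on closed geodesics [BM, Question 2.3.1].

### Previous results

For *generic* metrics on closed manifolds, Liokumovich and Staffa [LS] proved that nets are dense. Li and Staffa [LiS] ($d=2,3$) and Staffa [S] (all $d$) proved generic equidistribution. These nets may be closed geodesics and may have multiplicities.

Towards A, Hass and Morgan [HM] treated nearly round 2-spheres, and Cheng [Ch] gave open sets of examples in higher dimensions. Talipov [T] proved that, for generic metrics with $d\ge3$, nets that are not unions of closed geodesics are dense.

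Problem B was known for generic metrics, and whenever there are infinitely many closed geodesics. Recent preprints obtain the latter for all metrics on spheres and closed 3-manifolds [O], and on simply connected compact rank-one symmetric spaces [CDZ].

Problem C was known for surfaces [Th, Ba], and for manifolds with locally convex ends, by Chambers, Liokumovich, Nabutovsky and Rotman [CLNR]. Beach [Be] added a length bound in the latter case.

### New results

Let $SM$ be the unit tangent bundle, $\varphi_t$ the geodesic flow, and $PM=SM/\pm1$. For a net $N$, let $\mu_N$ be its length measure, lifted to $PM$ by tangent lines and normalized to mass one. Weak convergence is tested against bounded continuous functions.

A compactly supported measure $\mu$ on $PM$ is a *stationary varifold* if $\int\langle\nabla_uX,u\rangle\,d\mu=0$ for every smooth vector field $X$. A vector $u\in SM$ is *recurrent* if it is a limit point of $\varphi_tu$ both as $t\to+\infty$ and as $t\to-\infty$.

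**Theorem 1.** *Assume that recurrent vectors are dense in $SM$. Let $\mu$ be a probability measure on $PM$ that is either*

*(a) the image of a flow-invariant probability measure on $SM$, or*

*(b) a compactly supported stationary varifold.*

*Then there are connected stationary geodesic nets $N_j$, with all multiplicities equal to one and containing no closed geodesic, such that $\mu_{N_j}\to\mu$ weakly and $\operatorname{length}N_j\to\infty$.*

If $M$ has finite volume, the hypothesis holds by Poincaré recurrence, and we may take $\mu$ to be the Liouville measure.

**Corollary 2.** *If $M$ is closed, or complete of finite volume, it contains pairwise distinct nets $N_j$ as in Theorem 1 such that*
$$\frac1{\operatorname{length}N_j}\int_{N_j}f\ \longrightarrow\ \frac1{\operatorname{vol}M}\int_Mf$$
*for every bounded continuous $f$. Their tangent lines are dense in $PM$. In particular, A, B and C all have affirmative answers.*

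On a closed manifold, stationarity passes to weak limits, so Theorem 1(b) identifies all possible limits of normalized nets. Some hypothesis is needed, since $\mathbb R^d$ contains no net. Our nets have many vertices, and Bangert's original question on closed geodesics is not settled here.

### Method

Our first step resembles an idea of Giambò, Giannoni and Piccione [GGP]. They regard a curve as a family of portions and measure it by the largest energy of a portion. Descent then means shortening all the relevant portions at once, and criticality is a variational inequality. The obstructions to descent include broken geodesics, which they must avoid.

We apply simultaneous shortening to arbitrary finite families of geodesic segments, and we keep the obstructions. By Farkas' lemma these are balanced networks with real weights, and recurrence forces them to be abundant (§3). We make such a network nondegenerate (§4), perturb its weights to rational numbers (§5), and remove the multiplicities (§6). The metric is never changed. No theorem of [GGP] is used.

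From now on, recurrent vectors are assumed to be dense.

## 2. Segments and stars

A *segment* is a unit-speed geodesic $\gamma:[0,L]\to M$ with $|\gamma|=L>0$. Its *lift* is the curve $\pm\gamma'$ in $PM$. A segment is *regular* if its lift is injective and its endpoints $x,y$ are not conjugate along it.

A regular segment deforms smoothly with its endpoints and stays regular. Write $\ell(x,y)$ for its length and $u=\gamma'(0)$. We use the following standard facts about Jacobi fields.

- We have $\nabla_x\ell=-u$, and $\operatorname{Hess}_x\ell$ annihilates $u$.
- The mixed derivative $K=\partial_y\nabla_x\ell:T_yM\to T_xM$ has kernel $\mathbb R\gamma'(L)$ and image $u^\perp$.
- If $\gamma$ is prolonged beyond $y$, then $\frac d{dL}\operatorname{Hess}_x\ell(\xi,\xi)=-|J'(L)|^2$ for $\xi\perp u$, where $J$ is the Jacobi field with $J(0)=\xi$ and $J(L)=0$. This derivative is negative definite on $u^\perp$.

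Fix a positive continuous function $r$ on $M$, and call a segment *short* if its length is less than the value of $r$ at both endpoints. We take $r$ so small that short segments are regular and uniquely minimizing, with $\operatorname{Hess}_x\ell$ positive definite on $u^\perp$.

A *star* with centre $x$ is a finite family of regular segments from $x$, called legs, with weights $w_i>0$. We require that the initial directions $u_i$ span $T_xM$, that
$$\sum_i w_iu_i=0,$$
and that $H=\sum_i w_i\operatorname{Hess}_x\ell_i$ is invertible. The other endpoints of the legs are the *ends* of the star.

If all legs are short, $H$ is automatically positive definite, and we call the star *short*. Since the $u_i$ span, a star persists when its centre and ends are moved slightly, with weights that can be chosen smoothly.

Fix a short star with distinct ends, and let $B$ be its set of ends. There is a nonempty open set $U$ each of whose points is the centre of a star with ends $B$.

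**Lemma 3.** *There is a dense set $D\subset M$ each of whose points is the centre of a star with ends in $U$. Every point of $M$ is the centre of a star with ends in $D$.*

*Proof.* Let $O^+\subset SM$ be the open set of vectors whose geodesic meets $U$ at a positive time. By completeness, $O^+$ projects onto $M$. The open set $O=O^+\cap(-O^+)$ contains every recurrent vector of $O^+$, so its projection $D$ is dense.

For $x\in D$, choose a basis $u_1,\dots,u_d$ of $T_xM$ contained in $O$. Follow each direction $\pm u_i$ to a point of $U$, and give all $2d$ legs weight one. The legs can be taken regular. Indeed, conjugate points are isolated, a nonperiodic geodesic has injective lift, and on a periodic geodesic we can stop before a full period.

Now prolong all legs by $t$. The derivative of $H$ in $t$ is negative definite, so $H$ is invertible for all small $t>0$. This proves the first assertion. For the second, move the ends of a short star into $D$. ∎

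## 3. Simultaneous shortening

A *field* is an arbitrary section $v$ of $TM$, with no regularity assumed. Put
$$\delta_\gamma(v)=\langle v(\gamma(L)),\gamma'(L)\rangle-\langle v(\gamma(0)),\gamma'(0)\rangle .$$
This is the first variation of the length of $\gamma$. It is additive under subdivision, and it vanishes on the finite-dimensional space $\mathfrak k$ of Killing fields.

A *weighted net* is a finite formal sum $N=\sum w_i\gamma_i$, with real $w_i\ge0$, such that $\sum w_i\delta_{\gamma_i}(v)=0$ for all fields $v$. For a function $f$ on $PM$, we write $\int_Nf=\sum w_i\int_{\gamma_i}f$. For $N\neq0$, this defines $\mu_N$ as before.

Suppose that $\delta_\gamma(v)\le t|\gamma|$, with $t\ge0$, on the legs of a star with centre $x$ and ends $z_i$. Then $\langle v(x),u_i\rangle\ge-|v(z_i)|-t|\gamma_i|$. Since the $u_i$ span and $\sum w_iu_i=0$, we get
$$|v(x)|\le C\big(t+\max_i|v(z_i)|\big).\tag{1}$$
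The constant $C$ is locally uniform in $x$ when the ends are fixed.

The next lemma is analogous to the nonexistence of nonconstant convex functions on manifolds of finite volume [Y].

**Lemma 4.** *Suppose that $\delta_\gamma(v)\le c|\gamma|$ for all segments, where $c\ge0$. Then $v$ is locally bounded and continuous almost everywhere. If $c=0$, then $v\in\mathfrak k$.*

*Proof.* Local boundedness follows from (1). Put $h(u)=\langle v,u\rangle$ on $SM$. Then $h(\varphi_tu)-ct$ is nonincreasing in $t$. We claim that, for $t>0$ small (locally uniformly in $u$),
$$\limsup_{u'\to u}h(u')\le h(\varphi_{-t}u)+ct,\qquad \liminf_{u'\to u}h(u')\ge h(\varphi_tu)-ct.\tag{2}$$
To see this, join the base point of $\varphi_{-t}u$ to that of $u'$ by a short segment. As $u'\to u$, its initial direction tends to $\varphi_{-t}u$ within a fixed tangent space, and its final direction differs from $u'$ by $o(1)$. The hypothesis and local boundedness give the first inequality. The second follows on replacing $u$ by $-u$.

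By (2), $h$ is continuous at $u$ whenever $t\mapsto h(\varphi_tu)$ is continuous at $0$. So each orbit meets the Borel set of discontinuities of $h$ at only countably many times. By Fubini's theorem this set has Liouville measure zero. Hence $v$ is continuous almost everywhere.

Let $c=0$, and suppose that $h(u)>b>h(\varphi_Tu)$ for some $T>0$. By (2), there is a neighbourhood $W$ of $\varphi_{-t}u$ with $h>b$ on $W$ and $h<b$ on $\varphi_{T+2t}W$. By monotonicity, $W$ contains no recurrent vector, which is a contradiction. Thus $\delta_\gamma(v)=0$ for all $\gamma$.

Apply these equalities to $d$ short segments from $x$, with independent directions and fixed far endpoints. They determine $v(x)$ smoothly in $x$. Differentiating along geodesics now gives $\langle\nabla_uv,u\rangle=0$. ∎

**Proposition 5.**

*(a) There is a finite set $F_0$ of segments such that every field with $\delta_\gamma(v)\le0$ for all $\gamma\in F_0$ agrees on $B$ with a Killing field.*

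*(b) Let $f$ be bounded and continuous on $PM$, with $\int_Nf\ge0$ for every weighted net $N$. Then some field $v$ satisfies $\delta_\gamma(v)\le\int_\gamma f$ for all segments $\gamma$.*

*Proof.* Order the finite sets $F$ of segments by inclusion. Fix an ultrafilter on this directed set that contains all its tails. Let $|v|_B$ be the Euclidean norm of $v|_B$.

Suppose that fields $v_F$ satisfy $\delta_\gamma(v_F)\le t_F|\gamma|$ for $\gamma\in F$. By Lemma 3 and three applications of (1), for each $x$ and all sufficiently large $F$ we have
$$|v_F(x)|\le C_x(t_F+|v_F|_B).$$
So if $t_F$ and $|v_F|_B$ have finite limits along the ultrafilter, then $v_F$ has a pointwise limit along it.

If (a) fails, choose a counterexample $v_F$ for each $F$. After subtracting a Killing field and rescaling, $v_F|_B$ is a unit vector orthogonal to $\mathfrak k|_B$. The limit field has the same property. But it is Killing by Lemma 4, which is a contradiction.

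For (b), Farkas' lemma gives, for each $F$, a field $v_F$ with $\delta_\gamma(v_F)\le\int_\gamma f$ for $\gamma\in F$. Subtract a Killing field so that $v_F|_B\perp\mathfrak k|_B$. If $|v_F|_B\to\infty$ along the ultrafilter, the fields $v_F/|v_F|_B$ give the same contradiction as before. Otherwise the limit of $v_F$ is the required field. ∎

**Proposition 6.** *Every $\mu$ as in Theorem 1 is a weak limit of measures $\mu_N$ of nonzero weighted nets.*

*Proof.* The length measures of weighted nets form a convex cone. It suffices to show that $\mu$ lies in its weak closure. If it does not, the Hahn–Banach theorem gives $f$ as in Proposition 5(b) with $\int f\,d\mu<0$. Let $v$ be the resulting field. By Lemma 4 it is locally bounded and measurable.

*Case (a).* By the theorems of Birkhoff and Poincaré, there is a recurrent $u$ with $\int_0^Tf(\varphi_tu)\,dt\to-\infty$. This integral is at least $\langle v,\varphi_Tu\rangle-\langle v,u\rangle$, which is bounded along a sequence of return times. This is a contradiction.

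*Case (b).* We smooth $v$ by Riemannian convolution, in the manner of Greene and Wu. Let $c:[0,t]\to M$ be a smooth immersed curve. Apply the inequality for $v$ to the sides of finer and finer inscribed geodesic polygons, and sum. This gives
$$\langle v(c),c'\rangle\Big|_0^t\le\int_0^t\Big(|c'|^2f(c'/|c'|)+\sup_c|v|\cdot|\nabla_{c'}c'|\Big).\tag{3}$$

For $u,\xi\in T_xM$, let $\xi(t)$ be the parallel transport of $\xi$ along $\gamma(t)=\exp_x(tu)$, and put $c_{u,\xi}(t)=\exp_{\gamma(t)}\xi(t)$. Let $\rho_\varepsilon$ be a smooth radial probability density supported in $|\xi|\le\varepsilon$. On a relatively compact neighbourhood of the projection of $\operatorname{supp}\mu$, define $X_\varepsilon$ by
$$\langle X_\varepsilon(x),u\rangle=\int_{T_xM}\rho_\varepsilon(\xi)\,\langle v(\exp_x\xi),c_{u,\xi}'(0)\rangle\,d\xi .$$
The right side is linear in $u$. The substitution $y=\exp_x\xi$ shows that $X_\varepsilon$ is smooth.

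For unit $u$, the curves $c_{u,\xi}$ converge uniformly in $C^2$ to $\gamma$ as $\varepsilon\to0$. Parallel transport preserves $\rho_\varepsilon\,d\xi$. So averaging (3) over $\xi$, dividing by $t$, and letting $t\to0$ gives
$$\langle\nabla_uX_\varepsilon,u\rangle\le f(u)+o(1)$$
uniformly on $\operatorname{supp}\mu$. Stationarity now yields $\int f\,d\mu\ge0$, a contradiction. ∎

## 4. Nondegenerate frameworks

A *framework* $G$ is a finite simple graph $(V,E)$, with a point $x_a\in M$ for each vertex $a$ and a regular segment from $x_a$ to $x_b$ for each edge $ab$. **Different vertices may occupy the same point.** All our frameworks have vertices at the points of $B$.

The edge lengths $\ell_e$ are smooth functions near $x=(x_a)\in M^V$. A *field on $G$* is an element of $\bigoplus_aT_{x_a}M$. By (1) and Lemma 3, a Killing field vanishing on $B$ is zero. We therefore regard $\mathfrak k$ as a subspace of the fields on $G$.

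A *stress* is a vector $w\in\mathbb R^E$, of any signs, such that $x$ is a critical point of $\sum w_e\ell_e$. Let $Q_w$ be the Hessian of this function at $x$, and let $H_a$ be its diagonal block at the vertex $a$. Since lengths are invariant under Killing flows, $\mathfrak k\subset\ker Q_w$. We call $w$ *nondegenerate* if $\ker Q_w=\mathfrak k$.

Call $G$ *taut* if every field with $d\ell_e(v)\le0$ for all $e$ lies in $\mathfrak k$. By Stiemke's version of Farkas' lemma, $G$ is taut if and only if $\bigcap_e\ker d\ell_e=\mathfrak k$ and $G$ has a strictly positive stress. This is the criterion of Roth and Whiteley [RW] for tensegrities.

To *attach* a star is to add a new vertex at its centre, joined by the legs to distinct existing vertices at its ends. By Lemma 3, finitely many attachments *create* a new vertex at any prescribed point, adjacent to none of the vertices present beforehand.

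**Lemma 7.** *Taut frameworks exist. Adding an edge or attaching a star preserves tautness.*

*Proof.* Adding an edge only adds an inequality. For an attachment, subtract a Killing field and apply (1) with $t=0$.

For existence, subdivide the segments of $F_0$ into short ones. Start with the vertex set $B$. Create one vertex at each endpoint of these segments outside $B$, and add the segments as edges. Suppose that $d\ell_e(v)\le0$ for all $e$. By Proposition 5(a), after subtracting a Killing field, $v$ vanishes on $B$. Applying (1) to the stars in their order of attachment gives $v=0$. ∎

We need two constructions on a taut framework $G$.

**The stress of an attachment.** Attach a star $S$ with new centre $z$, weights $w_i$ and matrix $H$. The covector $\sum w_i\,d\ell_i$ has zero $z$-component and annihilates $\mathfrak k$. It is therefore a linear combination of the $d\ell_e$ for edges of $G$. Subtracting this combination gives a stress $\sigma_S$ whose diagonal block at $z$ is $H$.

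For a field $v$ with values $v_i$ at the ends, put
$$\Lambda_Sv=-H^{-1}\sum_i w_iK_iv_i,$$
where $K_i$ is the mixed derivative of the $i$th leg. Let $w$ be a stress of $G$, extended by zero. Eliminating the $z$-component gives, for $\varepsilon\ne0$,
$$\ker Q_{w+\varepsilon\sigma_S}=\{(v,\Lambda_Sv):\ v\in\ker(Q_w+\varepsilon R_S)\},\tag{4}$$
where $R_S$ is a fixed symmetric form. In particular, attachments preserve the existence of a nondegenerate stress.

**Doubling a vertex.** Given a vertex $a$ and a short star $S$ at $x_a$, create new vertices at the ends of $S$. Attach $S$ with a new centre $a'$, and add a second copy of its legs at $a$. The weights $w_i$ on the legs at $a$ and $-w_i$ on those at $a'$ form a stress. Its diagonal block at $a$ is positive definite.

**Proposition 8.** *Some taut framework has a nondegenerate stress.*

*Proof.* Let $\nu$ be the minimum of $\dim\ker Q_w$ over all stresses of all taut frameworks. Call a stress *optimal* if it attains $\nu$. Call a field on a taut framework *null* if it is a limit of fields lying in kernels of optimal stresses of that framework. It suffices to prove that null fields are Killing.

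*Step 1: two properties of null fields.* Let $w$ be optimal and $\sigma$ any stress. For small $\varepsilon$, the stress $w+\varepsilon\sigma$ has nullity at most $\nu$, hence exactly $\nu$. Its kernel therefore varies continuously with $\varepsilon$.

Given $v\in\ker Q_w$, choose $v_\varepsilon\to v$ with $(Q_w+\varepsilon Q_\sigma)v_\varepsilon=0$. Pairing with $v$ gives $Q_\sigma(v_\varepsilon,v)=0$. Passing to limits, we obtain
$$Q_\sigma(v,v)=0\quad\text{for every null field $v$ and every stress $\sigma$.}\tag{5}$$

The same continuity argument, applied to (4), shows that if $v$ is null, then $(v,\Lambda_Sv)$ is null after attaching $S$. A null field also stays null when an edge is added.

*Step 2: extension to $M$.* Fix a null field $v$, and extend it by the maps $\Lambda_S$ along any sequence of attachments. Double a vertex $a$ using a short star $S$.

The Hessian of the doubling stress, evaluated on $v$, has the form $\psi(v_a)-\psi(v_{a'})$. Here $\psi$ is a quadratic polynomial with positive definite leading part, whose minimum is at $\Lambda_Sv=v_{a'}$. So (5) gives
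$$v_a=\Lambda_Sv.\tag{6}$$

If two vertices occupy the same point, we can use the same star, ends and $a'$ for both. By (6), they carry the same vector. Any two sequences of attachments can be performed one after the other, and a vertex can be created at any point. Hence $v$ extends to a well-defined field on $M$, and $v(x)=\Lambda_Sv$ for every short star $S$ with centre $x$. Moving the centre with the ends fixed shows that $v$ is smooth.

*Step 3: $v$ is conformal and projective.* Fix $x$, and consider a short segment $\gamma$ from $x$ with direction $u$ and length $t$. Let $\theta(u,t)\in u^\perp$ be the covariant variation of $u$ when the endpoints move with velocity $v$. Thus $\theta(u,t)=J'(0)^\perp$, where $J$ is the Jacobi field agreeing with $v$ at both endpoints.

Equation (6) says that $\sum w_i\theta(u_i,t_i)=0$ for every short star at $x$. Every real relation $\sum c_iu_i=0$ among short legs is a difference of two short stars: add a large multiple of a fixed short star containing these legs. Therefore
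$$\theta(u,t)=Au$$
for a linear map $A$ independent of $t$. It is skew, since $Au\perp u$.

Letting $t\to0$ gives $Au=(\nabla_uv)^\perp$. So every vector is an eigenvector of $\nabla v-A$, and $\nabla v=A+\lambda(x)\,\mathrm{Id}$. That is, $v$ is conformal.

The independence of $t$ also shows that, for small $t\geq0$, the normal part of $v(\gamma(t))$ is the Jacobi field with initial data $(v(x)^\perp,Au)$. Hence $\nabla^2_{u,u}v+R(v,u)u$ is parallel to $u$. For a conformal field, the standard formula for the variation of the connection gives
$$\nabla^2_{u,u}v+R(v,u)u=2\,d\lambda(u)\,u-\nabla\lambda .$$
So $\nabla\lambda$ is parallel to every $u$. Since $d\ge2$, $\lambda$ is constant. (This is Weyl's argument that conformal and projective structure determine a metric up to scale.)

Now $\delta_\gamma(v)=\lambda|\gamma|$ for all segments. Lemma 4, applied to $v$ or $-v$, gives $v\in\mathfrak k$. ∎

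## 5. Integer weights and general position

Given a framework $G$, we form a larger framework $\widehat G$ by adding two vertices $y_0,y_1$, joined to each other and to every vertex of $G$.

For an edge $ab$ of $\widehat G$, let $u_{ab}$ be its direction at $a$, and let $K_{ab}$ be its mixed derivative, with values in the tangent space at $a$. A vector at $a$ is *transverse* if it is not a real multiple of any $u_{ab}$. In particular, transverse vectors are nonzero.

**Proposition 9.** *Let $N$ be a nonzero weighted net. There are $G$, $\widehat G$, a positive integer stress $w$ of $G$, positive integers $m_a$ $(a\in V)$, and disjoint sets $V_0,V_1\subset V$ such that the normalized measure of $(G,w)$ is arbitrarily close to $\mu_N$ and the following hold.*

1. *The stress $w$ is nondegenerate, every $H_a$ is invertible, and $m_am_b$ divides $w_{ab}$.*
2. *For $s=0,1$, the edges $y_sa$ with $a\in V_s$, weighted by $m_a$, form a star. Denote its matrix by $H_{y_s}$.*
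3. *The lifts of the edges of $\widehat G$ are pairwise disjoint.*
4. *For $s=0,1$ and $a\in V$, the following vectors are transverse:*
$$\xi_s=H_{y_s}^{-1}u_{y_sy_{1-s}},\qquad \eta_{a,s}=H_a^{-1}K_{ay_s}\xi_s.$$

*Proof.* *The framework.* Start with the framework of Proposition 8. Subdivide $N$ into short segments and merge repeated ones. Create one vertex at each endpoint, and add the segments as edges. The weights of $N$ define a stress $w_N\ge0$.

Next choose two short stars, each with $d+1$ legs, whose matrices are not scalar. To obtain such a star, use the directions of a regular simplex and make one leg much shorter than the others. Create disjoint sets $V_0,V_1$ of vertices at their ends. Finally, double every vertex present so far. Call the result $G$.

This framework is taut and has a nondegenerate stress. Each vertex has an invertible diagonal block for some stress: either its doubling stress or the stress of its attachment. Nondegeneracy and invertibility of all $H_a$ therefore hold on a nonempty Zariski-open subset of the vector space of stresses. Since there is a strictly positive stress, we can choose a strictly positive $w$ in this subset, arbitrarily near $w_N$.

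*Transversality.* Take $y_0,y_1$ near the centres of the two chosen stars. The balancing weights are unique up to scale, and $H_{y_s}$ remains nonscalar. Use minimizing segments for the new edges of $\widehat G$. These are unique and regular for $(y_0,y_1)$ in an open dense set, because cut loci are closed and have measure zero. On this set, the direction of a segment at one endpoint is a submersive function of the other endpoint.

The vector $\xi_s$ is transverse provided $u_{y_sy_{1-s}}$ is neither an eigenvector of $H_{y_s}$ nor parallel to any $H_{y_s}u_{y_sa}$ with $a\in V$. These are open dense conditions.

Given this, $K_{ay_s}\xi_s$ is nonzero and orthogonal to $u_{ay_s}$. Thus $\eta_{a,s}$ is nonzero and orthogonal to $H_au_{ay_s}$. It is transverse provided $\langle H_au_{ay_s},u_{ab}\rangle\ne0$ for every edge $ab$ of $\widehat G$. These conditions are also open and dense, since $H_a$ is symmetric and invertible.

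*General position.* Near $x$, the map $v\mapsto(d\ell_e(v))_{e\in E}$ has constant rank: its rank cannot drop, and its kernel always contains $\mathfrak k$. So the stresses form a vector bundle $\Sigma$ over a neighbourhood of $x$. We may therefore move all vertices of $\widehat G$ slightly, changing $w$ continuously and keeping the open conditions already obtained.

Let $e\ne e'$ be edges of $\widehat G$, and let $b$ be an endpoint of $e'$ that is not an endpoint of $e$. If their lifts meet, then $b$ lies on the complete geodesic extending $e$, a set of measure zero. By Fubini's theorem, almost every small perturbation satisfies property 3, which is also an open condition.

*Rationality.* We have $\dim\Sigma=|E|+\dim\mathfrak k$. At $(x,w)$, the kernel of the differential of the projection $\Sigma\to\mathbb R^E$ is contained in $\ker Q_w=\mathfrak k$. So the projection is a submersion there. A small change of $x$ therefore makes $w$ rational.

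Since $H_{y_s}$ is invertible, the implicit function theorem lets us make the weights of each of the two stars rational by a small change of $y_s$. Clear their denominators to define $m_a$ on $V_0\cup V_1$, and put $m_a=1$ elsewhere. Finally, multiply $w$ by a suitable integer. These rescalings preserve transversality. ∎

## 6. Removing the multiplicities

We now replace each vertex by a cloud of nearby vertices, joined by edges of weight one. Nabutovsky and Parsch [NP] discuss this idea and point out that it fails for planar nets with three fixed boundary points.

The difficulty is to prevent edges from overlapping. The vertices over $y_s$ will have consecutive degrees, which forces them to line up along $\xi_s$. Every other vertex will be tied to its own places on these two lines, which separates each cloud in transverse directions.

**Proposition 10.** *For $(G,w)$ as in Proposition 9, there are connected stationary geodesic nets of multiplicity one, containing no closed geodesic, whose normalized measures converge to that of $(G,w)$ and whose lengths tend to infinity.*

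*Proof.* **Step 1: colours.** Put $t_{ab}=w_{ab}/(m_am_b)$. Let $p>\max t_{ab}$ be prime, put $q=p^2$, and call the elements of $\mathbb F_p^2$ *colours*.

For $\tau\in\mathbb F_p$, let $A^{(\tau)}$ be the symmetric $0$–$1$ matrix whose $(c,c')$ entry is $1$ exactly when $c_2+c_2'-c_1c_1'=\tau$. Its row sums are $p$. Two distinct rows have inner product $1$ if their first coordinates differ, and $0$ otherwise. So its square is $pI$, plus the all-ones matrix, minus a positive semidefinite matrix. Hence its norm on functions of mean zero is at most $\sqrt p$.

Let $A_{ab}=A^{(1)}+\dots+A^{(t_{ab})}$. This is a $0$–$1$ matrix with row sums $pt_{ab}$. For families of functions $f_a:\mathbb F_p^2\to T_{x_a}M$, define
$$(\mathcal Mf)_a=H_af_a+\frac1p\sum_{b:\,ab\in E}m_am_b\,K_{ab}A_{ab}f_b .$$
On families of constant functions, $\mathcal M$ equals $Q_w$. It preserves the families of functions of mean zero, and there it equals $\operatorname{diag}(H_a)+O(p^{-1/2})$. Fix $p$ so large that it is invertible on that subspace.

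**Step 2: the graph.** Let $k\to\infty$ through multiples of $2q\prod m_a$. All error terms below are uniform over the vertices. The vertices over $y_s$ and over $a\in V$ are
$$Y_s=\{(s,j):1\le j\le k^5\},\qquad X_a=\{(a,i,l):1\le i\le qm_ak^2,\ 1\le l\le k^5\}.$$

Enumerate the colours as $c^1,\dots,c^q$. Colour $(a,i,l)$ according to $i$, repeating the pattern
$$c^1,\dots,c^q,c^q,\dots,c^1.$$
Each colour occurs on $m_ak^7$ vertices of $X_a$.

Divide $\{1,\dots,k^5\}$ into $qm_ak^2$ consecutive intervals $I_{a,i}$ of equal length $T_a=k^3/(qm_a)$. Say that $(a,i,l)$ *marks* the vertices $(0,j)$ with $j\in I_{a,i}$, and the vertex $(1,l)$. The edges are as follows.

- For $ab\in E$, join a vertex of $X_a$ of colour $c$ to a vertex of $X_b$ of colour $c'$ when $A_{ab}(c,c')=1$.
- Join $(0,j)$ to $(1,j')$ when $j+j'\le k^5$.
- If $a\notin V_s$, join each vertex of $X_a$ to the vertices of $Y_s$ that it marks. If $a\in V_s$, join it to those that it does not mark.

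This graph is simple. It is connected: any two vertices of $Y_1$ have a common neighbour, every vertex of $X_a$ has a neighbour in $Y_1$, and every vertex of $Y_0$ has a neighbour in $X_a$.

Put $n_a=pk^7/m_a$ for $a\in V$, and $n_{y_s}=qk^7$. For $ab\in E$, a vertex of $X_a$ has exactly $n_aw_{ab}$ neighbours in $X_b$. For $a\in V_s$, a vertex of $Y_s$ has $n_{y_s}m_a+O(k^5)$ neighbours in $X_a$. Apart from these, every vertex has $O(k^5)$ neighbours.

**Step 3: balancing.** Use normal coordinates at each vertex of $\widehat G$. Give each new vertex $\alpha$ a position $P_\alpha$ near the origin of its chart. Realize each new edge by deforming the corresponding segment of $\widehat G$.

Let $g_{ab}(z,z')$ be the coordinate gradient of $\ell_{ab}(z,z')$ in $z$. For $\alpha$ over a vertex $a$ of $\widehat G$, put
$$\Phi_\alpha(z)=\sum_{\beta\sim\alpha}g_{ab}(z,P_\beta),\qquad F_\alpha(P)=n_a^{-1}\Phi_\alpha(P_\alpha),$$
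where $b$ denotes the vertex below $\beta$. The configuration is balanced exactly when $F(P)=0$.

We use supremum norms. By the counts in Step 2 and the balancing of $w$ and of the two stars,
$$F(0)=O(k^{-2}),\qquad DF(P)=\mathcal D+O(k^{-2}+|P|).$$
Here $\mathcal D$ is the following operator. Write $\bar P_b(c')$ for the mean of $P$ over the vertices of colour $c'$ in $X_b$, and $z_b$ for its mean over all of $X_b$. Then
$$(\mathcal DP)_\alpha=\begin{cases}H_aP_\alpha+\dfrac1p\displaystyle\sum_{b:\,ab\in E}m_am_bK_{ab}(A_{ab}\bar P_b)(c),&\alpha\in X_a\text{ of colour }c,\\[3mm] H_{y_s}P_\alpha+\displaystyle\sum_{a\in V_s}m_aK_{y_sa}z_a,&\alpha\in Y_s.\end{cases}$$

Split the variables on $\bigcup X_a$ into three subspaces, using the bounded averaging projections.

- On functions constant on each $X_a$, the first line acts as $Q_w$, whose image is $\mathfrak k^\perp$.
- On functions of the colour with mean zero on each $X_a$, it acts as the invertible operator $\mathcal M$.
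- On functions with mean zero on each colour class, it acts as $\operatorname{diag}(H_a)$.

The second line can then be solved using $H_{y_s}^{-1}$. Thus the map $(P,Z)\mapsto\mathcal DP+Z$, where $Z\in\mathfrak k$ is evaluated at the origins of the charts, has a right inverse $\mathcal R$ bounded independently of $k$.

Put $\mathcal F(P,Z)_\alpha=F_\alpha(P)+Z(P_\alpha)$. For a suitable $C$ and large $k$, the map $\zeta\mapsto\zeta-\mathcal F(\mathcal R\zeta)$ is a contraction of the ball of radius $Ck^{-2}$. Its fixed point gives
$$F_\alpha(P)+Z(P_\alpha)=0\ \text{ for all }\alpha,\qquad |P|=O(k^{-2}).$$
The first variation of total length along the Killing field $Z$ vanishes. Writing $a$ for the vertex below $\alpha$, we get
$$0=\sum_\alpha n_a\,F_\alpha(P)\cdot Z(P_\alpha)=-\sum_\alpha n_a|Z(P_\alpha)|^2.$$
Hence $F(P)=0$. We fix this solution $P$.

**Step 4: separation.** We prove the following claim.

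*For large $k$, distinct vertices over the same vertex of $\widehat G$ have distinct positions. Up to sign and an error $o(1)$, their difference has the direction of $\xi_s$ in $Y_s$, and the direction of $\eta_{a,0}$ or $\eta_{a,1}$ in $X_a$.*

For $z=O(k^{-2})$ we have $D\Phi_\alpha(z)=n_a(H_a+o(1))$. So for $\alpha,\alpha'$ over the same vertex $a$ of $\widehat G$,
$$P_{\alpha'}-P_\alpha=-n_a^{-1}\big(H_a^{-1}+o(1)\big)\,(\Phi_{\alpha'}-\Phi_\alpha)(P_\alpha).\tag{7}$$
Also, replacing a neighbour $\beta$ by a vertex $\beta'$ over the same $b$ changes $\Phi_\alpha$ by
$$\big(K_{ab}+o(1)\big)(P_{\beta'}-P_\beta).\tag{8}$$

*The size of the clouds $X_a$.* Let $\Delta=O(k^{-2})$ be the largest diameter of these clouds. Put $\epsilon_{a,s}=-1$ if $a\in V_s$, and $\epsilon_{a,s}=1$ otherwise. For $\alpha=(a,i,l)$, the normalized contribution of the marked vertices at $z_a$ is $\lambda_{a,i}+\lambda'_{a,l}$, where
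$$\lambda_{a,i}=\frac{\epsilon_{a,0}}{n_a}\sum_{j\in I_{a,i}}g_{ay_0}(z_a,P_{0,j}),\qquad \lambda'_{a,l}=\frac{\epsilon_{a,1}}{n_a}\,g_{ay_1}(z_a,P_{1,l}).$$
There are $O(k^3)$ marked vertices, so evaluating at $P_\alpha$ instead of $z_a$ changes this contribution by $O(k^{-4}\Delta)$. The rest of the function $\Phi_\alpha$ depends only on $a$ and on the colour $c$ of $\alpha$.

Put $f_a(c)=\bar P_a(c)-z_a$. Taylor expansion of $F_\alpha(P)=0$ about the means $z_a,z_b$ gives
$$0=r_a+H_a'(P_\alpha-z_a)+\frac1p\sum_{b:\,ab\in E}m_am_bK'_{ab}(A_{ab}f_b)(c)+\lambda_{a,i}+\lambda'_{a,l}+O(\Delta^2+k^{-4}\Delta).\tag{9}$$
Here $r_a$, $H_a'=H_a+o(1)$ and $K'_{ab}=K_{ab}+o(1)$ do not depend on $\alpha\in X_a$.

Let $\omega$ be the largest difference between the averages of $\lambda_{a,i}$ over two colours in the same $X_a$. The average of $\lambda'_{a,l}$ is the same for all colours. Average (9) over each colour, and subtract the mean over colours. Since $\mathcal M$ is invertible on functions of mean zero, we obtain
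$$|f|=O(\omega+\Delta^2+k^{-4}\Delta).$$
Subtracting two instances of (9) now gives
$$P_{a,i',l'}-P_{a,i,l}=-(H_a')^{-1}\big(\lambda_{a,i'}-\lambda_{a,i}+\lambda'_{a,l'}-\lambda'_{a,l}\big)+O(\omega+\Delta^2+k^{-4}\Delta).\tag{10}$$

Since $|P|=O(k^{-2})$, the differences of the $\lambda_{a,i}$ are $O(k^{3-2-7})=O(k^{-6})$, and those of the $\lambda'_{a,l}$ are $O(k^{-9})$. Thus $\omega=O(k^{-6})$, and (10) gives
$$\Delta=O(k^{-6}).$$

*The clouds $Y_s$.* The vertex $(s,j+1)$ has the same neighbours in $Y_{1-s}$ as $(s,j)$, with one removed. This changes $\Phi$ by $u_{y_sy_{1-s}}+o(1)$. In each $X_a$, the two vertices have equally many neighbours, and their neighbour sets differ by $O(k^5)$ replacements. By (8), these contribute $O(k^5\Delta)=o(1)$. So (7) gives
$$P_{s,j+1}-P_{s,j}=-\frac1{qk^7}\big(\xi_s+o(1)\big).\tag{11}$$
Summing over $j$ proves the claim for $Y_s$.

*Vertices of $X_a$ with the same $i$.* The neighbour sets of $(a,i,l)$ and $(a,i,l+1)$ differ by a single replacement in $Y_1$. By (7), (8) and (11),
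$$P_{a,i,l+1}-P_{a,i,l}=\frac{\epsilon_{a,1}m_a}{pq}\,k^{-14}\big(\eta_{a,1}+o(1)\big).$$
Summing over $l$ proves the claim in this case.

*Vertices of $X_a$ with different $i$.* Passing from $I_{a,i}$ to $I_{a,i+1}$ shifts each of $T_a$ indices by $T_a$. By (8) and (11),
$$\lambda_{a,i+1}-\lambda_{a,i}=-\kappa_ak^{-8}\big(K_{ay_0}\xi_0+o(1)\big),\qquad\kappa_a=\frac{\epsilon_{a,0}}{pq^3m_a}.$$
In each period of the colouring, every colour occupies two positions, and the sum of these positions is the same for all colours. The leading terms therefore cancel in the differences of colour averages, so $\omega=o(k^{-8})$.

All the error terms in (10), and the differences of the $\lambda'_{a,l}$, are now $o(k^{-8})$. For $i'\ne i$ we obtain
$$P_{a,i',l'}-P_{a,i,l}=\kappa_ak^{-8}(i'-i)\big(\eta_{a,0}+o(1)\big).$$
This completes the proof of the claim.

**Step 5: the net.** For large $k$, all the new segments are regular. We show that their lifts are pairwise disjoint. For segments over different edges of $\widehat G$, this follows from property 3.

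Suppose that two segments over the same edge $ab$ share a tangent line. Parametrize both from the end over $a$. Both converge in $C^1$ to the segment $ab$, whose lift is injective. So the common tangent occurs with the same orientation, at parameters differing by $o(1)$. The two segments thus lie on one geodesic, and their initial parameters differ by $o(1)$, as do their final parameters.

Their initial points therefore coincide or differ in the direction $\pm u_{ab}+o(1)$. By Step 4 and property 4, the initial vertices are the same. Likewise the final vertices are the same. Since the graph is simple, the two edges are equal.

Let $N_k$ be the union of the segments. At every intersection or self-intersection, the branches have distinct tangent lines. Such intersections are isolated, hence finite in number. Declare them, and all the points $P_\alpha$, to be vertices. A branch passing through a vertex contributes two opposite unit vectors, and the segments ending there balance by Step 3. So $N_k$ is a connected embedded stationary geodesic net of multiplicity one.

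If $N_k$ contained a closed geodesic, its lift would be a circle in $PM$ contained in a finite union of pairwise disjoint compact arcs. This is impossible.

Finally, there are exactly $pq\,k^{14}w_{ab}$ segments over each edge $ab\in E$, and they converge uniformly in $C^1$ to that edge. There are only $O(k^{12})$ other segments, of bounded length. So $\operatorname{length}N_k\to\infty$, and $\mu_{N_k}$ converges to the normalized measure of $(G,w)$. ∎

**Proof of Theorem 1.** The weak topology on probability measures on $PM$ is metrizable. Apply Propositions 6, 9 and 10 in turn, and take a diagonal sequence. ∎
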